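\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\II}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pr}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Div}{\operatorname{div}}
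\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\begin{document}

\title{Nonlinear instability of anti-de Sitter space in high Sobolev norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that anti-de Sitter space is nonlinearly unstable as a solution of the Einstein vacuum equations in $3+1$ dimensions with reflecting boundary conditions. For every $k\geq10$ there are smooth initial data, arbitrarily close to those of anti-de Sitter space at the level of $k$ derivatives of curvature in $L^2$, whose evolution either fails to stay in a fixed $C^6$ neighborhood or becomes arbitrarily large at that same level of regularity. The proof combines the positivity of the gravitational time delay, the noncompactness of the isometry group, and Gaussian beams for the Bianchi system. This establishes the orbital instability asserted by the AdS instability conjecture, in these norms. The formation of a black hole is not addressed. In particular, the loss-free energy bounds for curvature which Ma and Szeftel proved near Kerr, and which enter the proof of Kerr stability, have no analog near the ground state with negative cosmological constant.
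\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{AdS instability conjecture}

We first present the equations, the solution under study, and the conjecture.

The Einstein vacuum equations with cosmological constant $\Lambda$, for a Lorentzian metric $g$ in four dimensions, read
\begin{equation}\label{EVE}
\Ric(g)=\Lambda g.
\end{equation}
When $\Lambda<0$ we normalize $\Lambda=-3$. The ground state is then \emph{anti-de Sitter space} (AdS), the member of mass zero of the Kerr--AdS family. It is the interior of $\R\times\Sigma$, where
\[
\Sigma=\{(x,y)\in\R\times\R^3:\ x^2+|y|^2=1,\ x\geq0\},\qquad g_0=x^{-2}\bar g_0,\qquad \bar g_0=-dt^2+g_{\Sp^3}.
\]
Light reaches the conformal boundary $\II=\R\times\Sp^2$ in finite time $t$, so a boundary condition is required. The \emph{reflecting boundary condition} prescribes on $\II$ the conformal class of $g_\II=-dt^2+g_{\Sp^2}$. Friedrich \cite{Fr95} proved that the resulting initial-boundary value problem is locally well-posed.

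The following conjecture is due to Dafermos--Holzegel \cite{DH}; see also Anderson \cite{An}.

\begin{conjecture}[AdS instability conjecture]\label{conj}
Under reflecting boundary conditions, AdS is a nonlinearly unstable solution of \eqref{EVE}: there are arbitrarily small perturbations of its initial data which do not remain small. Moreover, such perturbations can lead to the formation of a black hole.
\end{conjecture}

We prove the first assertion, in Sobolev norms of any sufficiently high order.

\subsection{Bianchi system}

If $g$ solves \eqref{EVE} and $\bar g=\Omega^2g$ is a conformal compactification, the rescaled Weyl tensor $W^a{}_{bcd}=\Omega^{-1}\mathrm{Weyl}^a{}_{bcd}$ satisfies the Bianchi system
\[
\bar\nabla_aW^a{}_{bcd}=0 .
\]
The Teukolsky equations are obtained by differentiating this system. We work with the system itself. On the exact AdS background, its solutions with reflecting boundary conditions are uniformly bounded \cite{HLSW}. The instability is therefore a nonlinear effect.

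\subsection{State of the art on stability for the Einstein vacuum equations}

\subsubsection{The case $\Lambda\geq0$}
Nonlinear stability is known for de Sitter space \cite{Fr86}, Minkowski space \cite{CK}, slowly rotating Kerr--de Sitter \cite{HV} and slowly rotating Kerr \cite{KS}. It was recently obtained for all subextremal Kerr spacetimes by Hintz \cite{Hi} and by Szeftel \cite{Sz}. The latter proof uses the energy-Morawetz estimates of Ma--Szeftel \cite{MS}. On a dynamical perturbation of Kerr, these bound the energy of the Teukolsky variables for all times by the initial energy \emph{of the same order} and the source terms. Our starting point is the question whether a bound of this type can hold when $\Lambda<0$.

\subsubsection{The case $\Lambda<0$}
Anderson \cite{An} gave a rigidity argument against \emph{asymptotic} stability of AdS. Bizo\'n--Rostworowski \cite{BR} found numerical evidence for Conjecture \ref{conj} in the spherically symmetric Einstein--scalar field system. Dias--Horowitz--Santos \cite{DHS} found secular terms in formal perturbation theory for the vacuum equations.

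Moschidis proved instability, with formation of trapped surfaces, for the spherically symmetric Einstein--null dust system with an inner mirror \cite{Mo1} and Einstein--massless Vlasov system \cite{Mo2}. His data are small in scale-invariant norms of low regularity. On Kerr--AdS, Holzegel--Smulevici \cite{HS} showed that linear waves can decay as slowly as logarithmically, and conjectured nonlinear instability. Kehle--Moschidis \cite{KM} obtained growth of Sobolev norms for a nonlinear model wave equation on Schwarzschild--AdS. To our knowledge, the orbital instability of AdS was open for the vacuum equations.

\subsection{First version of the main result}

The precise statement is Theorem \ref{thm:main}.

\begin{theorem}[Main theorem, rough version]\label{thm:rough}
Let $k\geq10$, $\epsilon>0$ and $K>0$. There are smooth time-symmetric vacuum initial data, $\epsilon$-close to those of AdS in $H^{k+2}$ and exactly Schwarzschild--AdS near infinity, whose evolution under reflecting boundary conditions satisfies one of the following alternatives.
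\begin{enumerate}
\item At some time it is, in no coordinate system, $\de_0$-close to AdS in $C^6$. Here $\de_0>0$ is an absolute constant.
\item At some time the $L^2$ norm of $\nabla^k\mathrm{Riem}$, on a geometrically defined region of unit size, exceeds $K$.
\end{enumerate}
In particular, AdS is not orbitally stable in $H^{k+2}$.
\end{theorem}

\begin{remark}
A few comments on Theorem \ref{thm:rough} are in order.
\begin{itemize}
\item No matter field and no inner boundary are involved, and $k$ can be arbitrarily large.
\item Alternative (1) includes breakdown of the solution. We do not determine which alternative occurs, and we give no bound on the time.
\item Smallness and growth are measured at the same order. We do not exclude stability with a loss of derivatives.
\item Norms refer to the cylinder $(\II,g_\II)$, which is fixed by the boundary condition. We take the quotient by diffeomorphisms which are the identity on $\II$, and not by the conformal group of $\II$. The proof uses this: our data have their center of mass far from the origin.
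\item The second assertion of Conjecture \ref{conj}, and the conjecture of \cite{HS} for black holes, are not proved here.
\end{itemize}
\end{remark}

\subsection{Strategy of the proof}

We argue by contradiction, and assume that neither alternative occurs for any $\epsilon$-small data.

\subsubsection{Stability bounds the blueshift}
To a solution of size $\epsilon/2$ we add a gravitational wave packet of comparable size and of frequency $\la\to\infty$. The packet follows a reflected null geodesic. If its frequency is multiplied by $E$, its norm is multiplied by $E^{k+3/2}$. Hence $E\leq B$ for all times, where $B$ depends only on $k,\epsilon,K$. We use Gaussian beams \cite{Ra}; their energy was related to the blueshift by Sbierski \cite{Sb}.

\subsubsection{Light is delayed at every crossing}
We take a background of very small positive mass which has an axis. In AdS, a light ray along the axis has period $2\pi$. In our background the period exceeds $2\pi$ by an amount which is bounded below for all times. Positivity of the time delay goes back to Woolgar \cite{Wo}, Gao--Wald \cite{GW} and Page--Surya--Woolgar \cite{PSW}, and the maximum principle behind it to Galloway \cite{Ga}. Uniformity in time follows from compactness and conservation of mass. Thus the phases of the rays drift without bound. No perturbation theory over long times is needed.

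\subsubsection{Displacing the background}
Now translate the data by a large isometry of hyperbolic space. If the background is small enough, the translated data are still small. They describe a light body oscillating at nearly the speed of light, and the translation acts on the phases of the rays by a M\"obius map with large distortion. We show that the drift of phases is incompatible with the bound $B$ holding both before and after the translation. Physically, the oscillating body accelerates radiation, much as a moving wall does for a vibrating string \cite{Co}.

\subsection{Overview of the paper}

Section \ref{sec:form} recalls the conformal formalism and defines the norms. Section \ref{sec:basic} proves an estimate comparing two solutions. Section \ref{sec:main} states the main theorem and deduces it from three propositions, which are proved in Sections \ref{sec:data}, \ref{sec:delay} and \ref{sec:beam}.

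\section{Conformal formalism}\label{sec:form}

\subsection{Initial data and developments}

Let $\ga_0=x^{-2}g_{\Sp^3}$ be the hyperbolic metric and let $r=|y|/x$. The Schwarzschild--AdS metric of mass $m$ induces on its static slices
\[
\ga^{(m)}=\frac{dr^2}{1+r^2-2m/r}+r^2g_{\Sp^2},\qquad \ga^{(0)}=\ga_0 .
\]

\begin{definition}
An \emph{admissible datum} is a smooth Riemannian metric $\ga$ on $\{x>0\}\subset\Sigma$, of scalar curvature $R(\ga)=-6$, which near $\{x=0\}$ is the image of some $\ga^{(m)}$ under an isometry of $\ga_0$.
\end{definition}

The pair $(\ga,0)$ solves the constraint equations. It also satisfies the compatibility conditions at $\II$ to all orders, since Schwarzschild--AdS does.

\begin{definition}
A \emph{development} of $\ga$ is a solution $g$ of \eqref{EVE} on the interior of $M=J_0\times\Sigma$, where $J_0\ni0$ is an open interval with coordinate $\tau$, with the following properties.
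\begin{enumerate}
\item For a boundary defining function $\Omega$, the metric $\bar g=\Omega^2g$ is smooth and Lorentzian on $M$.
\item The slices $\Sigma_\tau$ are spacelike, $\pr_\tau$ is timelike, and $g$ induces $(\ga,0)$ on $\Sigma_0$.
\item The boundary $\pr M$ is identified with an open subset of $\II$ by a conformal map which preserves the time orientation and is the identity on $\{0\}\times\Sp^2$.
\end{enumerate}
A \emph{slab} is a subset of $M$ on which $\tau$ ranges over a compact interval containing $0$.
\end{definition}

The letter $t$ always denotes the time on $\II$. Developments exist locally by \cite{Fr95}.

\subsection{Rescaled Weyl tensor}

We use the following standard facts \cite{Fr95,AM}. The boundary is umbilic for $\bar g$, with unit normal $\nu=\bar\nabla\Omega$. The tensor $W$ is smooth on $M$. It satisfies $\Div W=0$, where $(\Div W)_{bcd}=\bar\nabla_aW^a{}_{bcd}$. Since the boundary is conformally flat,
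\begin{equation}\label{BC}
W(\nu,X,Y,Z)=0\qquad\text{for all }X,Y,Z\text{ tangent to }\pr M.
\end{equation}
Equivalently, $W$ is invariant under the reflection of the tangent space in $\pr M$.

Choose $\Omega$ so that $\bar g$ induces $g_\II$. Then $\TT=W(\nu,\cdot,\nu,\cdot)$ is trace-free and divergence-free on $\pr M$.

On $\Sigma_0$ the magnetic part of $W$ vanishes. Its electric part is $\Omega^{-1}(\Ric(\ga)+2\ga)$, with a suitable sign convention.

A \emph{Weyl field} is a tensor $U$ with the algebraic symmetries of $W$. Its Bel--Robinson tensor $Q[U]$ is symmetric, is comparable to $|U|^2$ when evaluated on future timelike vectors, and satisfies $|\Div Q[U]|\lesssim|U||\Div U|$; see \cite{CK}. When $\Omega$ is changed and $U$ is rescaled as $W$ is, the $3$-forms ${}^*Q[U](X,Y,Z,\cdot)$ are unchanged.

\subsection{Conformal field equations}

We recall Friedrich's equations in the language of tractors \cite{BEG}. Let $\theta^a$ be a $\bar g$-orthonormal coframe, with dual frame $e_a$, connection forms $\omega^a{}_b$ and Schouten forms $L^a$. Define an $\mathfrak{so}(2,4)$-valued $1$-form $\A$ by
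\[
(d+\A)(\sigma,\mu^a,\varrho)=\big(d\sigma-\mu_a\theta^a,\ \ d\mu^a+\omega^a{}_b\mu^b+\varrho\,\theta^a+\sigma L^a,\ \ d\varrho-\mu_aL^a\big).
\]
Changes of $\Omega$ and of the coframe act as gauge transformations with values in the subgroup $\mathrm P\subset SO(2,4)$ which stabilizes the ray through $(0,0,1)$. We allow all $\mathrm P$-valued gauge transformations.

A \emph{gauge} is thus a section of a principal $\mathrm P$-bundle $\mathcal G$, and $\A$ is the pull-back of the Cartan connection. The latter identifies each tangent space of $\mathcal G$ with $\mathfrak{so}(2,4)$. In every gauge, $\theta^a$ can be read off from $\A$ and determines a compactification $\bar g$. The Levi-Civita coefficients of $\bar g$ are linear in the $\A(e_a)$.

For a solution of \eqref{EVE}, the section $I=(\Omega,\bar\nabla^a\Omega,-\frac14(\square_{\bar g}\Omega+\Omega\tr L))$ is parallel. In every gauge,
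\begin{equation}\label{CFE}
dI+\A I=0,\qquad d\A+\A\wedge\A=F,\qquad e_a(W^a{}_{bcd})+(\A(e)*W)_{bcd}=0 .
\end{equation}
Here $*$ is bilinear with constant coefficients. Writing $I=(\Omega,I^a,\cdot)$ and $W^a{}_b=\frac12W^a{}_{bcd}\theta^c\wedge\theta^d$, the curvature is
\[
F(\sigma,\mu^a,\varrho)=\big(0,\ W^a{}_b(\Omega\mu^b-\sigma I^b),\ \mu_aW^a{}_bI^b\big).
\]
The system \eqref{CFE} is regular at $\Omega=0$. By \eqref{BC}, $F$ vanishes on pairs of vectors tangent to $\pr M$.

For $\Omega=1$ we speak of a \emph{physical gauge}. It is defined in the interior, and has $L^a=-\frac12\theta^a$ and $I=(1,0,\frac12)$.

\subsection{Norms}

For an admissible datum we set, using the round metric on $\Sigma$,
\[
\|\ga\|_k=\|x^2(\ga-\ga_0)\|_{H^{k+2}(\Sigma)}+\|x^{-1}(\Ric(\ga)+2\ga)\|_{H^k(\Sigma)} .
\]

\begin{definition}
A \emph{chart at time $t$} is an embedding $\chi:[t-5,t+5]\times\Sigma\to M$ which is the identity on the boundary. It is a \emph{$\de$-chart} if $\|x^2\chi^*g-\bar g_0\|_{C^6}\leq\de$. We set
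\[
d_k(t)=\inf_\chi\|x^2\chi^*g-\bar g_0\|_{H^{k+2}},
\]
with $d_k(t)=\infty$ if there is no chart at time $t$. A development is \emph{controlled} if it has a $\de_0$-chart at every time $t\in\R$.
\end{definition}

Near $\pr M$ there are unique Fefferman--Graham coordinates, in which
\begin{equation}\label{FG}
\rho^2g=d\rho^2+h_\rho,\qquad h_\rho=g_\II+\rho^2h^{(2)}+O(\rho^3).
\end{equation}
They are obtained by solving the noncharacteristic equation $|d\rho|_{\rho^2g}=1$ and following the gradient lines of $\rho$. They depend continuously, in $C^1$, on $\bar g\in C^6$. If there is a $\de_0$-chart at time $t$, they are defined for $\rho\leq\frac14$ and $|t'-t|\leq2$, where $\rho^2g$ is $C^1$-close to its AdS value. We then put
\[
\NN_k(t)=\big\|\nabla^k\mathrm{Riem}(g)\big\|_{L^2(\mathcal U_t)},\qquad \mathcal U_t=\{\tfrac1{10}\leq\rho\leq\tfrac15,\ |t'-t|\leq1\}.
\]
Here $\nabla$ is the connection of $g$, and the norm is computed with $d\rho^2+dt^2+g_{\Sp^2}$. This quantity involves no choice of gauge and vanishes for AdS. By the Sobolev and Moser inequalities, if $d_k(t)$ is small enough then there is a $\de_0$-chart at time $t$ and
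\begin{equation}\label{Nd}
\NN_k(t)\leq C_k\,d_k(t).
\end{equation}

\subsection{Choices of constants}

The constant $\de_0>0$ is small and absolute. The constants $k\geq10$, $\epsilon$ and $K$ are given. We then choose, in this order, a large blueshift bound $B$, a large translation parameter $\beta$, a ball $\DD$, a small amplitude $a$, a number $n$ of reflections, and a frequency $\la\to\infty$. The symbols $O$ and $o$ involving $\la$ refer to this last limit, with everything else fixed.

\section{Basic estimates for the Bianchi system}\label{sec:basic}

\subsection{Energy estimate}

\begin{lemma}\label{lem:energy}
Let $U$ be a Lipschitz Weyl field on a slab $[0,T]\times\Sigma$ satisfying \eqref{BC}. Then
\[
\|U\|_{L^2(\Sigma_\tau)}\leq C\|U\|_{L^2(\Sigma_0)}+C\int_0^\tau\|\Div U\|_{L^2(\Sigma_{\tau'})}d\tau'.
\]
The constant is uniform when $\A$ varies in a small $C^0$ neighborhood of a given one, with $\A(\pr_\tau)$ fixed.
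\end{lemma}

\begin{proof}
Integrate the divergence of $Q[U](\pr_\tau,\pr_\tau,\pr_\tau,\cdot)$ and use Gr\"onwall's inequality. The flux $Q[U](\pr_\tau,\pr_\tau,\pr_\tau,\nu)$ through $\pr M$ vanishes, because $Q[U]$ and $\pr_\tau$ are invariant under the reflection in $\pr M$ while $\nu$ changes sign.
\end{proof}

\subsection{Comparison of two developments}

Write $\|u(\tau)\|_j=\sum_{|\alpha|\leq j}\|\pr^\alpha u\|_{L^2(\Sigma_\tau)}$, where $\pr$ includes $\pr_\tau$.

\begin{proposition}\label{prop:comp}
Let $g_1$ be a development of $\ga_1$, with a smooth gauge $(\A_1,I_1,W_1)$ on a slab $[0,T]\times\Sigma$. Let $\DD\subset\{x>0\}$ be compact. Suppose that $\ga$ is admissible, that $\ga=\ga_1$ outside $\DD$, and that $\|\ga-\ga_1\|_{H^{k+1}}$ is small enough in terms of the preceding objects. Let $(M,g)$ be a controlled development of $\ga$.

Then the slab embeds in $M$, by a map which is the identity on $\Sigma_0$ and respects the identifications with $\II$. On it, $g$ has a gauge with
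\[
\A(\pr_\tau)=\A_1(\pr_\tau),\qquad I=I_1,
\]
in which $u=(\de\A,\de W)=(\A-\A_1,W-W_1)$ satisfies
\begin{equation}\label{comp}
\|u(\tau)\|_j\leq C\|\ga-\ga_1\|_{H^{j+2}}\quad(0\leq j\leq k),\qquad \|\de\A\|_{L^2(\Sigma_0)}\leq C\|\ga-\ga_1\|_{H^1}.
\end{equation}
\end{proposition}

\begin{proof}
\step1 \emph{The gauge.} On the interior of $\Sigma_0$, choose a physical gauge for $g_1$ with $e_0$ normal to $\Sigma_0$. Apply the Gram--Schmidt process to its frame to get a physical gauge for $g$. Apply to the latter the transformation which takes the physical gauge of $g_1$ to the given one.

This defines a lift of $\Sigma_0$ to the bundle $\mathcal G$ of $g$, along which $I=I_1$. The tangential part of $\de\A$ is supported in $\DD$ and involves at most one derivative of $\ga-\ga_1$. The difference $\de W$ involves at most two. The lift is smooth up to $\pr\Sigma$, because the transformation relating it to a smooth gauge solves a linear differential system whose coefficients are smooth up to $\pr\Sigma$.

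Starting from this lift, solve for each $z\in\Sigma$ the ordinary differential equation in $\mathcal G$ whose velocity, measured by the Cartan connection, is $\mathfrak a(\tau,z):=\A_1(\pr_\tau)$. Along the solutions $\pr_\tau I+\mathfrak aI=0$, so $I=I_1$ and in particular $\Omega=\Omega_1$. Hence curves starting in the interior stay there, and by continuity curves starting on $\pr M$ stay on $\pr M$. As long as $\de\A$ is small in $C^0$, the projection to $M$ is a local diffeomorphism with spacelike slices, and we obtain a gauge with $\A(\pr_\tau)=\mathfrak a$.

\step2 \emph{The equations.} The $\tau i$ component of the second equation of \eqref{CFE} is
\[
\pr_\tau\A_i-\pr_i\mathfrak a+[\mathfrak a,\A_i]=F_{\tau i}.
\]
Subtracting the equations for $g_1$, we get
\begin{align}
\pr_\tau\de\A&=c_1\,\de W+c_2(u)\,\de\A,\label{trans}\\
\Div_{1}\de W&=c_3(u)\,\de\A+c_4(u)\,\de\A\,\pr\de W.\label{diffW}
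\end{align}
The coefficients are smooth in the point and in $u$, and $\Div_1$ is the divergence of $\bar g_1$.

On the boundary, $\nu$ has the same frame components $I^a$ for both solutions, so $\de W$ satisfies \eqref{BC}. Also $F$ vanishes on tangent vectors, so the part of $\de\A$ tangent to the boundary solves a homogeneous linear equation with zero data, and vanishes. Both solutions therefore induce the same metric on the boundary of the slab. Their two identifications with $\II$ agree on the initial sphere, hence everywhere by Liouville's theorem.

\step3 \emph{The estimates.} Assume as a bootstrap hypothesis that $\|u\|_{k-1}$ is small, and let $j\leq k$. Since $k\geq10$, a product of derivatives of $u$, each of order at most $j$ and of total order at most $j+1$, is bounded in $L^2$ by $C\|u\|_j$. By \eqref{trans},
\[
\|\de\A(\tau)\|_j\lesssim\|u(0)\|_j+\int_0^\tau\|u\|_j .
\]
The same bound holds for $\|u(\tau)\|_{j-1}$, by integration in $\tau$.

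To estimate $\de W$, use a partition of unity. Near the boundary, rotate the frames by a fixed Lorentz transformation so that $\nu=e_3$. Then \eqref{BC} has constant coefficients and is preserved by tangential derivatives. Commute the third equation of \eqref{CFE} with $j$ tangential derivatives near the boundary, and with $j$ arbitrary derivatives in the interior. Lemma \ref{lem:energy} for $\bar g$ bounds these derivatives of $\de W$ by the same quantity as above.

The symbol $U\mapsto\xi_aU^a{}_{bcd}$ is injective on Weyl fields when $\xi$ is not null. So the Bianchi system expresses the normal derivative of $\de W$ through tangential derivatives and lower order terms, and by induction we control all derivatives of order $j$. For the same reason, together with \eqref{trans}, we have $\|u(0)\|_j\lesssim\|\ga-\ga_1\|_{H^{j+2}}$. Gr\"onwall's inequality gives \eqref{comp}. The case $j=k-1$ improves the bootstrap hypothesis.

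\step4 \emph{Continuation.} Suppose the gauge is constructed for $\tau<\tau_*\leq T$. Its slices are compact and spacelike with boundary on $\pr M$, so they are Cauchy surfaces, and the map to $M$ is an embedding. The top of a $\de_0$-chart at a late time lies in the future of every boundary point of the slab. Hence all these slices lie between $\Sigma_0$ and that top, in a compact subset of $M$.

The curves of Step 1 project to timelike curves in this set, which have finite length and converge as $\tau\to\tau_*$. Their lifts converge too. Indeed, a lift is determined by parallel transport along the projected curve and by the solution of a linear equation with coefficient $\mathfrak a$, and both have limits. The construction therefore extends past $\tau_*$, which completes the proof.
\end{proof}

Taking $\ga=\ga_1$, in both time directions, gives uniqueness.

\begin{corollary}\label{cor:uniq}
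If $\ga$ has a controlled development, every slab of every development of $\ga$ embeds in it isometrically, respecting $\Sigma_0$ and $\II$. In particular, a controlled development has a time reflection isometry $\iota$, and every rotation of $\Sigma$ preserving $\ga$ extends to an isometry of it.
\end{corollary}

\section{Statement and proof of the main theorem}\label{sec:main}

\subsection{Statement of the main theorem}

\begin{theorem}[Instability of AdS, precise version]\label{thm:main}
There is an absolute constant $\de_0>0$ with the following property. For every integer $k\geq10$ and all $\epsilon,K>0$, there is an admissible datum $\ga$ with $\|\ga\|_k<\epsilon$ which has no controlled development satisfying
\[
\sup_{t\in\R}\NN_k(t)\leq K.
\]
\end{theorem}

By \eqref{Nd}, we obtain orbital instability in its usual form.

\begin{corollary}
For each $k\geq10$ there is $\de_k>0$ such that, for every $\epsilon>0$, some admissible datum with $\|\ga\|_k<\epsilon$ satisfies $\sup_td_k(t)\geq\de_k$ in each of its developments.
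\end{corollary}

\subsection{Main intermediary results}

We may assume that $\epsilon$ is small. Suppose that the theorem fails, that is:
\begin{equation}\tag{H}\label{H}
\text{every admissible $\ga$ with $\|\ga\|_k<\epsilon$ has a controlled development with $\sup_t\NN_k\leq K$.}
\end{equation}

\subsubsection{Initial data}

\begin{definition}
An admissible datum $\ga$ is \emph{deformable} in a compact set $\DD\subset\{x>0\}$ if the following holds. Let $h_\la$ be smooth symmetric tensors supported in $\DD$, with
\begin{equation}\label{hla}
\|h_\la\|_{H^{j+2}}=O(\la^{j-k}),\qquad \|DR[\ga]h_\la\|_{H^j}=o(\la^{j-k}),\qquad j\in\{0,k\}.
\end{equation}
Then for large $\la$ there are $q_\la$ supported in $\DD$ such that $\ga+q_\la$ is admissible and
\[
\|q_\la-h_\la\|_{H^{j+2}}=o(\la^{j-k}),\qquad j\in\{0,k\}.
\]
\end{definition}

This property is preserved when $\ga$ and $\DD$ are transported by an isometry of $\ga_0$.

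\begin{proposition}\label{prop:data}
Let $\DD=\{|y|\leq y_0\}$ with $0<y_0<1$. For small $a>0$ there are admissible data $\ga_a$, deformable in $\DD$ and invariant under the reflections $y_i\mapsto-y_i$, which equal $\ga^{(m(a))}$ outside $\DD$, with $m(a)>0$. As $a\to0$, we have $m(a)\to0$ and $\ga_a\to\ga_0$ in $H^{k+2}(\DD)$.
\end{proposition}

\subsubsection{Axial rays}

Let $N,S\in\pr\Sigma$ be the poles $y=(0,0,\pm1)$. Let $\vt\in[0,\pi]$ be the round distance to $N$. It parametrizes the axis $\{y_1=y_2=0\}$.

Consider a controlled development of a datum which is invariant under the rotation by $\pi$ about the axis. By Corollary \ref{cor:uniq}, this rotation extends to an isometry. Its fixed set is a totally geodesic timelike strip, bounded by the lines $\R\times\{N\}$ and $\R\times\{S\}$. The null curves of the strip are null geodesics. We continue them at the boundary by reflection, keeping the tangential part of the momentum covector, and call them \emph{axial rays}.

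In a $\de_0$-chart, an axial ray leaving one pole at time $t$ is close to the corresponding ray of AdS. So it reaches the other pole transversally at a time $t'$ with $|t'-t-\pi|\leq\frac14$.

Let $\mathsf F(t)$ be the time at which the ray leaving $(t,N)$ next returns to $N$. For $\vt\in(0,\pi)$, let $t_0(\vt)<t_1(\vt)<\cdots$ be the successive times of arrival at $N$ of the ray which starts from the point $\vt$ of $\Sigma_0$ in the direction of $N$. Then
\begin{equation}\label{order}
0<t_0(\vt)\leq\pi+\tfrac14,\qquad t_{n+1}=\mathsf F(t_n).
\end{equation}
The upper bound holds because this ray cannot cross the ray leaving $(0,S)$.

Let $\zeta$ be the momentum covector of the ray, normalized by $\zeta(\pr_\vt)=1$ on $\Sigma_0$. Let $E_n=\zeta(\pr_t)>0$ be its energy at the arrival $t_n$. In a family of null geodesics, the pairing of $\zeta$ with the variation field is constant along each geodesic, and it is preserved by reflection. Hence
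\begin{equation}\label{En}
E_n\,\pr_\vt t_n=1 .
\end{equation}
In particular $t_n$ is increasing. For the same reason, so is $\mathsf F$.

\subsubsection{Time delay and blueshift}

\begin{proposition}\label{prop:delay}
In a controlled development of $\ga_a$ there is $c>0$ such that
\[
c\leq \mathsf F(t)-t-2\pi\leq1\qquad\text{for all }t\in\R.
\]
\end{proposition}

Let $J$ be the segment $\frac\pi3\leq\vt\leq\frac{2\pi}3$ of the axis.

\begin{proposition}\label{prop:blue}
Assume \eqref{H}. There is $B=B(k,\epsilon,K)$ with the following property. Let $\ga$ be admissible, invariant under the rotation by $\pi$, and deformable in a neighborhood of $J$. Suppose $\|\ga\|_k\leq\epsilon/2$. Then in its controlled development
\[
\pr_\vt t_n\geq B^{-1}\qquad\text{on $J$, for all }n\geq0.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}

Assume \eqref{H}, and let $B$ be given by Proposition \ref{prop:blue}.

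\step1 \emph{The translation.} For $\beta>3$, let $\Theta$ be the increasing diffeomorphism of $\R$ with $\Theta(0)=0$ and $\tan(\Theta(t)/2)=\beta\tan(t/2)$. It satisfies
\begin{equation}\label{mob}
\Theta'(t)=\frac{\beta}{\cos^2(t/2)+\beta^2\sin^2(t/2)}\leq\frac1{\beta\sin^2(t/2)} .
\end{equation}
There is an isometry $\Psi$ of AdS which preserves $\{t=0\}$, acts on it as a hyperbolic translation along the axis, and acts on the axial strip by $t\pm\vt\mapsto\Theta(t\pm\vt)$. Thus $\Psi$ acts by $\Theta$ both on the axis of $\Sigma_0$ and on the line $\R\times\{N\}$. Since $\beta>3$, the segment $J'=\Theta^{-1}(J)$ lies strictly between $N$ and $J$.

Choose $\DD$ to contain $J$ and $J'$ in its interior. Then choose $a$ so small that
\[
\|\ga_a\|_k\leq\epsilon/2,\qquad \|\Psi_*\ga_a\|_k\leq\epsilon/2 .
\]
This is possible because $\Psi$ is a fixed smooth conformal map of $\Sigma$.

Let $t_n$ be the arrival times in the controlled development of $\ga_a$. Composing the identification of its boundary with $\Psi$ gives a development of $\Psi_*\ga_a$. By Corollary \ref{cor:uniq}, the arrival times for $\Psi_*\ga_a$ are therefore $\Theta\circ t_n\circ\Theta^{-1}$. Applying Proposition \ref{prop:blue} to both data, we get for all $n$
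\begin{equation}\label{two}
t_n'\geq B^{-1}\ \text{ on }J,\qquad (\Theta\circ t_n\circ\Theta^{-1})'\geq B^{-1}\ \text{ on }J.
\end{equation}

\step2 \emph{Most rays from $J'$ arrive near $2\pi\mathbb Z$.} Let $w=\beta^{-1/2}$ and $\mathcal Z=2\pi\mathbb Z+[-w,w]$. Measure subsets of $J'$ by the length of their image under $\Theta$, so that $J'$ has measure $\pi/3$.

By \eqref{order}, $t_0(\vt)<t_1(\tilde\vt)$ for all $\vt,\tilde\vt$. Since $\mathsf F$ is increasing,
\begin{equation}\label{inter}
t_n(\vt)<t_{n+1}(\tilde\vt)\qquad\text{for all }\vt,\tilde\vt,n.
\end{equation}
Hence $t_n(J')$ is an interval of length at most $2\pi+1$. By \eqref{mob}, the set $\Theta(t_n(J')\setminus\mathcal Z)$ has length at most $C/(\beta w)$, with $C$ absolute. The second bound in \eqref{two} then shows that, for each $n$,
\begin{equation}\label{bad}
\{\vt\in J':t_n(\vt)\notin\mathcal Z\}\quad\text{has measure at most }CB\beta^{-1/2}.
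\end{equation}
We take $\beta$ so large that $CB\beta^{-1/2}<\pi/12$ and $2w<\pi/(3B)$, and also $w<1$.

\step3 \emph{The contradiction.} Let $\vt_*$ divide $J'$ into two intervals of measure $\pi/6$. By Proposition \ref{prop:delay}, the sequence $t_n(\vt_*)-2\pi n$ increases to infinity with steps at most $1$. So there are integers $n,j$ with
\[
|t_n(\vt_*)-2\pi j-\pi|\leq1 .
\]
By \eqref{bad}, there are $\vt_-<\vt_*<\vt_+$ in $J'$ such that $t_n(\vt_-)$, $t_{n+1}(\vt_-)$ and $t_n(\vt_+)$ all belong to $\mathcal Z$. Monotonicity of $t_n$ forces
\[
t_n(\vt_-)\leq2\pi j+w,\qquad t_n(\vt_+)\geq2\pi(j+1)-w .
\]
Next, $t_{n+1}(\vt_-)\leq2\pi(j+1)+w+1$. As this number lies in $\mathcal Z$, it is at most $2\pi(j+1)+w$.

Now $J$ lies beyond $\vt_+$, and \eqref{inter} holds. Therefore
\[
t_n(J)\subset[t_n(\vt_+),t_{n+1}(\vt_-)]\subset[2\pi(j+1)-w,\ 2\pi(j+1)+w].
\]
But the first bound in \eqref{two} says that $t_n(J)$ has length at least $\pi/(3B)>2w$. Thus \eqref{H} is false, and Theorem \ref{thm:main} is proved. \qed

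\subsection{Structure of the rest of the paper}

The three remaining sections are independent of each other. They prove Propositions \ref{prop:data}, \ref{prop:delay} and \ref{prop:blue}, in that order.

\section{Construction of initial data}\label{sec:data}

We prove Proposition \ref{prop:data} by Corvino's method \cite{Cor}; see \cite{CD} for the hyperbolic case. The use of Bogovskii operators in this context is due to \cite{MOT,CCN}. Let $H^j_\DD$ denote the space of $H^j$ functions or tensors supported in $\DD$. Integrals are taken with respect to $\ga_0$.

\step1 \emph{A right inverse at $\ga_0$.} Let $\LL=DR[\ga_0]$ and $\pi=h-(\tr h)\ga_0$. Then $\LL h=\Div\Div\pi-\tr\pi$, so that
\[
\int V\LL h=\int\langle\nabla^2V-V\ga_0,\pi\rangle .
\]
The operator $V\mapsto\nabla^2V-V\ga_0$ annihilates $V_0=1/x$ and $V_i=y_i/x$. In the coordinates $y$, so does $V\mapsto x^{-1}\pr^2(xV)$. These operators have the same principal part, and the $1$-jets of the $V_\mu$ span all $1$-jets, so they are equal. The volume form is $x^{-4}dy$, and we deduce
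\[
\LL h=x^5\pr_i\pr_j(x^{-5}\pi^{ij}).
\]

The Bogovskii operator on a ball is a pseudodifferential operator of order $-1$ which preserves support in the closed ball and inverts the divergence on functions of integral zero \cite{CM}. We apply it twice and symmetrize. This gives a pseudodifferential operator $\RR:H^j_\DD\to H^{j+2}_\DD$ of order $-2$, with
\[
\LL\RR=\Pi,\qquad \Pi f=f-\sum_\mu\varphi_\mu\int fV_\mu .
\]
Here the $\varphi_\mu$ are smooth functions supported in $\DD$ and dual to the $V_\mu$. Note that $\Pi\LL=\LL$ on $H^{j+2}_\DD$. All choices can be made equivariant under the reflections $y_i\mapsto-y_i$.

\step2 \emph{A linear perturbation carrying mass.} We claim that there is a smooth reflection-invariant $h_0$, supported in $\DD$, with
\[
\LL h_0=0,\qquad \kappa:=\int V_0\,D^2R[\ga_0](h_0,h_0)<0 .
\]
Let $A\neq0$ be a smooth invariant trace-free tensor supported in $\DD$, with $A(\nabla y_3,\cdot)=0$. Set $h=\omega^{-1}A\cos(\omega y_3)$. As $\omega\to\infty$, $\LL h$ tends weakly to zero in $L^2$, so $\RR\LL h\to0$ in $H^1$.

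After an integration by parts, $\kappa$ is a quadratic form which is continuous on $H^1_\DD$. On transverse traceless tensors its principal part is $-\frac12\int V_0|\nabla h|^2$. Hence $h_0=h-\RR\LL h$ has the required properties for large $\omega$.

\step3 \emph{The data $\ga_a$.} Let $\eta(r)$ vanish near $r=0$ and equal $1$ outside a compact subset of the interior of $\DD$. Define $\tilde\ga^{(m)}$ by replacing $m$ with $m\eta(r)$ in $\ga^{(m)}$. Then $R(\tilde\ga^{(m)})+6=4m\eta'/r^2$. We solve
\[
R(\tilde\ga^{(m)}+ah_0+\RR f)=-6
\]
for $m\in\R$ and a reflection-invariant $f\in\Pi H^k_\DD$.

At $a=0$, the linearization is $(f,m)\mapsto f+4m\eta'/r^2$. It is an isomorphism onto the invariant elements of $H^k_\DD$, because these are orthogonal to $V_1,V_2,V_3$, and $\int4V_0\eta'/r^2=16\pi$. Since $\LL h_0=0$, the implicit function theorem gives a solution with $(f,m)=O(a^2)$. Pairing the equation with $V_0$ yields
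\[
16\pi m=-\tfrac12\kappa a^2+O(a^3)>0 .
\]
The resulting metric is $\ga_a=\ga_0+ah_0+O(a^2)$ in $H^{k+2}(\DD)$.

It is smooth. Indeed, $R(\ga)$ is quasilinear, with principal coefficients depending on $\ga$ alone. So $f$ solves a pseudodifferential equation of order zero whose principal symbol is $1+O(a)$ near $\DD$. If $f\in H^j$, the coefficients are in $H^{j+2}$ and the other terms are in $H^{j+1}$. Elliptic regularity gives $f\in H^{j+1}$, and we iterate.

\step4 \emph{A right inverse at $\ga_a$.} Let $Y_i$ be the Killing fields of $\ga_0$ with $Y_iV_0=V_i$ and $Y_iV_j=\de_{ij}V_0$. Let $h_i$ be the Lie derivative of $h_0$ along $Y_i$, so that $\LL h_i=0$. By invariance under isometries,
\[
\int V\,D^2R(h_0,h_i)=-\frac12\int(Y_iV)\,D^2R(h_0,h_0).
\]
By the reflection symmetry, $\int V_i\,D^2R(h_0,h_0)=0$. Hence the matrix $\int V_\mu D^2R(h_0,h_\nu)$ is
\[
\mathsf K=\mathrm{diag}(\kappa,-\kappa/2,-\kappa/2,-\kappa/2).
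\]
For $j\in\{0,k\}$, consider the map $(f,c)\mapsto DR[\ga_a](\RR f+\sum c_\nu h_\nu)$ from $\Pi H^j_\DD\times\R^4$ to $H^j_\DD\simeq\Pi H^j_\DD\times\R^4$. It has the block form
\[
\begin{pmatrix}1+O(a)&O(a)\\ O(a)&a\mathsf K+O(a^2)\end{pmatrix},
\]
so it is invertible for small $a>0$. This gives a right inverse $\RR_a$ of $DR[\ga_a]$ which is bounded from $H^j_\DD$ to $H^{j+2}_\DD$ for both values of $j$.

\step5 \emph{Deformability.} Write $R(\ga_a+q)=-6+DR[\ga_a]q+\mathcal Q(q)$. For $q$ small in $L^\infty$, Moser's inequality gives $\|\mathcal Q(q)\|_{H^j}\lesssim\|q\|_{L^\infty}\|q\|_{H^{j+2}}$. Given $h_\la$ satisfying \eqref{hla}, consider the map
\[
q\mapsto h_\la-\RR_a\big(DR[\ga_a]h_\la+\mathcal Q(q)\big)
\]
on the set $\{\|q\|_{H^2}\leq C\la^{-k},\ \|q\|_{H^{k+2}}\leq C\}$, with $C$ large. By interpolation, the elements of this set tend to zero in $C^2$ as $\la\to\infty$. So for large $\la$ the map preserves the set and is a contraction in $H^2$.

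Its fixed point $q_\la$ satisfies $R(\ga_a+q_\la)=-6$ and $\|q_\la-h_\la\|_{H^{j+2}}=o(\la^{j-k})$ for $j\in\{0,k\}$. It is the sum of a smooth tensor and a term $\RR f$, so it is smooth by the argument of Step 3. Proposition \ref{prop:data} follows. \qed

\section{Uniform time delay}\label{sec:delay}

We now prove Proposition \ref{prop:delay}. For $p=(t_p,N)$, let $\mathcal C_p=\{t=t_p+\vt\}\subset\II$ be the light cone of $p$ in the boundary. Let $\ell=\pr_t+\pr_\vt$ be its generator.

\subsection{Conservation of mass}

\begin{lemma}\label{lem:mass}
In a controlled development of $\ga_a$ we have, for every $p=(t_p,N)$,
\[
\int_{\mathcal C_p}\TT(\ell,\ell)\sin^2\vt\,d\mathrm{vol}_{\Sp^2}=c_0\,m(a),
\]
where $c_0\neq0$ is an absolute constant.
\end{lemma}

\begin{proof}
The vector field
\[
X=\big(1-\cos(t-t_p)\cos\vt\big)\pr_t+\sin(t-t_p)\sin\vt\,\pr_\vt
\]
is conformal Killing on $\II$, so the current $\TT(X,\cdot)$ is conserved. On $\mathcal C_p$ we have $X=\sin^2\vt\,\ell$, so the left-hand side is the flux of this current.

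On $\{t=0\}$, the data $\ga^{(m)}$ give $\TT(\pr_t,\pr_\vt)=0$, and $\TT(\pr_t,\pr_t)$ is a fixed nonzero multiple of $m$. Since $\cos\vt$ has mean zero on $\Sp^2$, the flux through $\{t=0\}$ is $c_0m$.
\end{proof}

\subsection{Rigidity in the absence of delay}

\begin{lemma}\label{lem:rigid}
Let $\bar g$ be a $C^5$ metric on $[-5,5]\times\Sigma$ with $\|\bar g-\bar g_0\|_{C^5}\leq C\de_0$. Assume that $g=x^{-2}\bar g$ solves \eqref{EVE} and that $\bar g$ induces the conformal class of $g_\II$. Suppose that a null geodesic leaves $p=(0,N)$ transversally to the boundary and first returns to it at $(t',S)$, where $\pi-\frac14\leq t'\leq\pi$. Then $\TT(\ell,\ell)=0$ on $\mathcal C_p$.
\end{lemma}

\begin{proof}
\step1 \emph{The two fronts.} Extend $\bar g$ to a metric close to $\bar g_0$ on $[-5,5]\times\Sp^3$. Use polar coordinates $(\vt,\omega)$ on $\Sp^3$ centered at $N$. The set $\Sigma$ corresponds to $\omega$ in a closed hemisphere $\mathbb H$.

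For $|s-\pi|\leq\frac12$, the future cone of $p$ and the past cone of $(s,S)$ are regular from their vertices up to the slice $\{t=\pi/2\}$. They meet this slice in $C^2$ graphs $\vt=u(\omega)$ and $\vt=v_s(\omega)$, close to $\pi/2$ and $3\pi/2-s$ respectively.

The boundary is umbilic, so null geodesics tangent to it remain in it. Hence
\begin{equation}\label{eq}
u=\pi/2,\qquad v_s=3\pi/2-s\qquad\text{on }\pr\mathbb H .
\end{equation}
On each cone, the map from the initial direction of a generator to its angular position at a given time is $C^1$-close to the identity and preserves $\pr\mathbb H$. So the generators through interior points of $\mathbb H$ lie in $\{x>0\}$, apart from the vertex, and are transversal to the boundary at the vertex. They therefore have infinite $g$-affine length in the direction of the vertex.

\step2 \emph{Signs of the expansions.} For $g$, the expansion $\Upsilon$ and the shear $\hat\chi$ of either cone, in the future direction, satisfy Raychaudhuri's equation
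\[
\Upsilon'=-\tfrac12\Upsilon^2-|\hat\chi|^2 .
\]
A positive value of $\Upsilon$ leads to blow-up at finite affine distance in the past, and a negative value leads to blow-up in the future. By Step 1,
\begin{equation}\label{signs}
\Upsilon[u]\leq0\leq\Upsilon[v_s]\qquad\text{in the interior of }\mathbb H .
\end{equation}
Moreover $\Upsilon$ is nonincreasing. So if equality holds at a point of either front, then $\Upsilon$ and $\hat\chi$ vanish on the whole generator between that point and the vertex.

\step3 \emph{The maximum principle.} Let $s_*$ be the least $s\geq\pi-\frac12$ for which $\min_{\mathbb H}(v_s-u)\leq0$. We have $s_*>\pi-\frac12$. The given geodesic shows that $v_{t'}=u$ at an interior point, so $s_*\leq t'\leq\pi$.

The function $v_{s_*}-u$ is nonnegative and vanishes at an interior point. Indeed, if $s_*<\pi$ it is positive on $\pr\mathbb H$ by \eqref{eq}, and if $s_*=\pi$ then $s_*=t'$.

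Both expansions in \eqref{signs} are taken along the future null normal pointing towards $S$. They are thus given by the same quasilinear elliptic operator,
\[
\Upsilon[u]=-a^{AB}(\omega,u,\pr u)\pr_A\pr_Bu+b(\omega,u,\pr u),\qquad a^{AB}>0 .
\]
By \eqref{signs}, $v_{s_*}-u$ is a nonnegative supersolution of a linear elliptic equation with locally bounded coefficients. The strong maximum principle gives $v_{s_*}=u$ on $\mathbb H$. So $s_*=\pi$ by \eqref{eq}, and equality holds in \eqref{signs}.

By Step 2, the shear vanishes along all interior generators from $p$ to $(\pi,S)$. The equation for $\hat\chi'$ then gives $W(Z,\ell',Z,\ell')=0$ for every generator $\ell'$ and every $Z\perp\ell'$. By continuity this holds on the boundary generators, where we may take $Z=\nu$. This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:delay}}

The upper bound follows from $|t'-t-\pi|\leq\frac14$ for each of the two crossings. For the lower bound, it suffices to show that the delays $t'-t-\pi$ of all crossings have a positive infimum.

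Suppose not. Exchanging the poles if necessary, there are axial rays leaving points $(s_j,N)$ with delay at most $1/j$. Take a $\de_0$-chart at each time $s_j$ and translate it to time $0$. A subsequence of the metrics converges in $C^5$.

The rays converge to a null geodesic of the limit metric which satisfies the hypothesis of Lemma \ref{lem:rigid}. So $\TT(\ell,\ell)=0$ on $\mathcal C_p$ in the limit. But $\TT$ involves only three derivatives of the metric, so it converges uniformly, and the identity of Lemma \ref{lem:mass} passes to the limit. This contradicts $m(a)>0$. \qed

\section{Blueshift estimates}\label{sec:beam}

It remains to prove Proposition \ref{prop:blue}. Let $g_1$ be the controlled development of $\ga$. Fix a point $z_0\in J$ and an integer $n$. Let $\Gamma$ be the axial ray from $z_0$ towards $N$, with momentum $\zeta$ and affine parameter $v$. By \eqref{En}, we must prove that $E_n\leq B$.

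We work on a slab $[0,T]\times\Sigma$ containing $\mathcal U_{t_n}$, with $T$ large; if $t_n\le 1$ we use only the part of $\mathcal U_{t_n}$ in the future of $\Sigma_0$. Choose $\Omega$ invariant under $\iota$, equal to $\rho$ near the boundary, and equal to $x$ on $\Sigma_0$ near $z_0$. Below, $C_k$ and $c_k$ are positive constants depending only on $k$.

\subsection{Gaussian beams with reflection}

Glue two copies of the spacetime along the boundary, using the coordinates \eqref{FG}. There is no term linear in $\rho$ in \eqref{FG}, so $\bar g_1$ extends to a $C^{2,1}$ metric on the double. The exchange $\varsigma$ of the two copies is an isometry. The reflected ray $\Gamma$ lifts to an unbroken null geodesic $\hat\Gamma$ of the double. We fix a long compact segment of it, extending to both sides of $\Sigma_0$.

\begin{lemma}\label{lem:beam}
For each $\nn>0$ there are Lipschitz Weyl fields $U_\la$ on the double, supported in an arbitrarily small neighborhood of $\hat\Gamma$, such that on spacelike slices, locally uniformly along the segment,
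\[
\|U_\la\|_{L^2}=O(1),\qquad \|\Div U_\la\|_{L^2}=O(\la^{-1/2}).
\]
Moreover, as measures,
\begin{equation}\label{meas}
Q[U_\la]^{abcd}\,d\mathrm{vol}\rightharpoonup\nn\,\zeta^a\zeta^b\zeta^c\zeta^d\,dv\quad\text{on }\hat\Gamma .
\end{equation}
Their self-dual parts are given by \eqref{beam} below.
\end{lemma}

\begin{proof}
\step1 \emph{The phase.} Choose smooth coordinates $(s,z)$ near $\hat\Gamma$ in which the level sets of $s$ are spacelike. Near $z_0$, arrange that $\{s=0\}=\Sigma_0$ and $z=y$ on it. Write $\hat\Gamma=\{z=z(s)\}$. Write the sheet of the null cone containing $\zeta$ as $\{(-H(s,z,\xi),\xi)\}$, and let $\xi(s)$ be the spatial part of $\zeta$. Set
\[
\psi=\xi(s)\cdot(z-z(s))+\tfrac12Z(s)(z-z(s))\cdot(z-z(s)).
\]
Here $Z$ solves the Riccati equation of geometric optics, with $Z(0)=i\,\mathrm{Id}$. The solution exists along the whole segment and has $\operatorname{Im}Z>0$; see \cite{Ra}.

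The function $H$ is $C^{2,1}$ in $(s,z)$ and analytic in $\xi$. So $\psi$ is $C^{1,1}$, and Taylor's formula gives
\[
\pr_s\psi+H(s,z,\pr_z\psi)=O(|z-z(s)|^3).
\]
Extend $\zeta$ off $\hat\Gamma$ as $\zeta=(-H(s,z,\pr_z\psi),\pr_z\psi)$. This is a complex null covector field of class $C^{1,1}$, and $d\psi=\zeta+O(|z-z(s)|^3)$.

\step2 \emph{The amplitude.} In two-spinor notation, factor $\zeta^{AA'}=o^A\tilde o^{A'}$, with $o$ of class $C^{1,1}$ and parallel along $\hat\Gamma$. On $\hat\Gamma$, $\tilde o$ is a multiple of $\bar o$. With a cut-off $\eta$ of small support, equal to $1$ near $0$, put
\begin{equation}\label{beam}
\phi_{ABCD}=\la^{3/4}\eta(z-z(s))\Big(b(s)\,o_Ao_Bo_Co_D+\la^{-1}\phi'_{ABCD}(s)\Big)e^{i\la\psi}.
\end{equation}
Since $\zeta^{AA'}o_A=0$, the terms of order $\la$ in $\bar\nabla^{AA'}\phi_{ABCD}$ carry a factor $O(|z-z(s)|^3)$. The terms of order one vanish on $\hat\Gamma$ provided that
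\[
i\,\tilde o^{A'}o^A\phi'_{ABCD}=-\bar\nabla^{AA'}(b\,o_Ao_Bo_Co_D)\qquad\text{on }\hat\Gamma .
\]
Contraction with $o^A$ maps the symmetric spinors of valence four onto those of valence three. So this equation can be solved for $\phi'$ exactly when its right-hand side is annihilated by $\tilde o_{A'}$. Since $o$ is parallel along $\hat\Gamma$, that condition is the linear ordinary differential equation
\[
\zeta_{AA'}\bar\nabla^{AA'}b+\big(\tilde o_{A'}\bar\nabla^{AA'}o_A\big)b=0 .
\]
We solve it with $b(0)\neq0$, and choose a Lipschitz $\phi'$. Then
\[
|\bar\nabla^{AA'}\phi_{ABCD}|\lesssim\la^{3/4}e^{-c\la|z-z(s)|^2}\big(\la|z-z(s)|^3+|z-z(s)|+\la^{-1}\big),
\]
which is $O(\la^{-1/2})$ in $L^2$ on each slice. Let $U_\la$ be the real Weyl field with self-dual part $\phi$.

\step3 \emph{The conservation law.} The tensor $Q[U_\la]$ is a constant multiple of $\phi\bar\phi$. So it converges to a measure $f(v)\zeta^a\zeta^b\zeta^c\zeta^d\,dv$ on $\hat\Gamma$, with $f>0$. Its divergence tends to zero in $L^1$. Hence, for every symmetric test tensor $X$,
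\[
0=\int f\,\zeta^a\zeta^b\zeta^c\zeta^d\,\bar\nabla_aX_{bcd}\,dv=\int f\,\frac d{dv}\big(X(\zeta,\zeta,\zeta)\big)\,dv .
\]
So $f$ is constant. It equals $\nn$ after $b(0)$ is rescaled.
\end{proof}

The number $\nn$ does not depend on the choice of $\Omega$, by the conformal invariance of ${}^*Q$. On the original slab we define
\[
\Phi_\la=(1+\iota^*)(1+\varsigma^*)U_\la .
\]
This field satisfies \eqref{BC} exactly, and $\Div_1\Phi_\la=O(\la^{-1/2})$ in $L^2(\Sigma_\tau)$. It concentrates on $\Gamma$ and on a second axial ray, which meets $\Gamma$ at isolated points.

On $\Sigma_0$ the magnetic part of $\Phi_\la$ vanishes. Its electric part equals, up to $o(1)$ in $L^2$,
\[
\mathsf E_\la=\la^{3/4}\operatorname{Re}\big(\eta Ae^{i\la\psi}\big).
\]
Here $A$ is a symmetric tensor with constant components, which at $z_0$ is trace-free and transverse to $\xi(0)$. Since $\zeta(\pr_\vt)=1$ and $x^2\ga$ is close to the round metric, $|A|^2\leq C\nn$ with $C$ absolute.

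\subsection{Nonlinear solutions following the beam}

\step1 \emph{The data.} Set
\[
h_\la=2\,x(z_0)\,|\xi(0)|_\ga^{-2}\,\la^{-k-2}\,\mathsf E_\la .
\]
On transverse traceless tensors, the principal part of the linearized Ricci tensor is $-\frac12\Delta$, and that of the linearized scalar curvature vanishes. Each factor $|z-z_0|$ gains $\la^{-1/2}$ in $L^2$. Thus $h_\la$ satisfies \eqref{hla}, and
\[
D\Ric[\ga]h_\la=x\,\la^{-k}\mathsf E_\la+o(\la^{-k})\quad\text{in }L^2 .
\]
By deformability, we obtain admissible data $\ga_\la=\ga+q_\la$. Only the terms in which all derivatives fall on $e^{i\la\psi}$ survive in the limit, so
\[
\limsup_{\la\to\infty}\|\ga_\la\|_k\leq\epsilon/2+C_k\nn^{1/2}.
\]
We fix $\nn^{1/2}=\epsilon/(4C_k)$. By \eqref{H}, for large $\la$ the datum $\ga_\la$ has a controlled development $g_\la$ with $\NN_k\leq K$.

By interpolation, $q_\la\to0$ in $H^{k+1}$, so Proposition \ref{prop:comp} applies. Uniformly on the slab, it gives
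\begin{equation}\label{sizes}
\|u\|_0=O(\la^{-k}),\qquad \|u\|_{k-1}=o(1),\qquad \|u\|_k=O(1).
\end{equation}
On $\Sigma_0$, we have in addition $\la^k\de\A\to0$ and $\la^k\de W-\Phi_\la\to0$ in $L^2$.

\step2 \emph{Comparison with the beam.} We claim that
\begin{equation}\label{close}
\sup_{0\leq\tau\leq T}\|\la^k\de W-\Phi_\la\|_{L^2(\Sigma_\tau)}\to0 .
\end{equation}
Let $c_1$ be the coefficient in \eqref{trans}, which is independent of $\la$, and put
\[
G=\int_0^\tau c_1\Phi_\la\,d\tau',\qquad \mathsf r=\la^k\de W-\Phi_\la,\qquad \mathsf b=\la^k\de\A-G .
\]
The vector $\pr_\tau$ is timelike and $\zeta$ is null. So the $\pr_\tau$ derivative of each phase in $\Phi_\la$ is bounded away from zero on the support of the corresponding term. One integration by parts in $\tau$ gives $\|G\|_{L^2(\Sigma_\tau)}=O(\la^{-1})$.

By \eqref{sizes}, $u$ is bounded in $C^1$. So \eqref{trans} and \eqref{diffW} imply
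\[
|\pr_\tau\mathsf b|\lesssim|\mathsf r|+|\mathsf b|+|G|,\qquad |\Div_1\mathsf r|\lesssim|\mathsf b|+|G|+|\Div_1\Phi_\la| .
\]
The field $\mathsf r$ satisfies \eqref{BC}, and $\mathsf r$ and $\mathsf b$ are $o(1)$ initially. Lemma \ref{lem:energy} and Gr\"onwall's inequality prove \eqref{close}.

\subsection{End of the proof of Proposition \ref{prop:blue}}

By \eqref{sizes}, $\bar g_\la\to\bar g_1$ in $C^6$, and the identifications with $\II$ are the same. So the Fefferman--Graham coordinates of $g_\la$ converge to those of $g_1$ near $\mathcal U_{t_n}$.

After its reflection at time $t_n$, the ray $\Gamma$ crosses $\mathcal U_{t_n}$. In these coordinates $\rho^2g_1$ is $C^1$-close to its AdS value. So on this crossing $\zeta(\pr_t)\simeq E_n$ and $|dv|\simeq|dt|/E_n$, with absolute constants. We evaluate \eqref{meas} with $\Omega=\rho$. Let $\phi_\la$ be the self-dual part of $\Phi_\la$. On the crossing, away from the second ray, we find
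\[
|\phi_\la|^2d\mathrm{vol}\rightharpoonup d\mu\simeq\nn\,E_n^3\,|dt| .
\]
Choose a cut-off $0\leq\eta_1\leq1$, supported in the interior of $\mathcal U_{t_n}$ and away from the second ray, such that $\int\eta_1\,d\mu\simeq\int\eta_1^2\,d\mu\simeq\nn E_n^3$. On its support, which we take close to $\Gamma$, the beam is smooth.

The tensor $\nabla^k\mathrm{Riem}$ is the $k$-th covariant derivative of $\Omega W$. By \eqref{sizes}, every term in it which contains fewer than $k$ derivatives of $u$, or is at least quadratic in $u$, converges in $L^2$ to its value for $g_1$. Hence, on the support of $\eta_1$ and in frame components,
\[
\nabla^k_{\pr_t,\dots,\pr_t}\mathrm{Riem}(g_\la)=\nabla^k_{\pr_t,\dots,\pr_t}\mathrm{Riem}(g_1)+\rho\,\pr_t^k\de W+o(1)\quad\text{in }L^2 .
\]
Pair the self-dual part of this identity with $\rho^{-1}\eta_1\phi_\la$. The first term on the right contributes $o(1)$, since $\phi_\la$ tends weakly to zero. In the second term, integrate by parts $k$ times and use \eqref{close}. The pairing then converges to
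\[
i^k\int\eta_1\,\zeta(\pr_t)^k\,d\mu ,
\]
whose modulus is at least $c_k\nn E_n^{k+3}$. On the other hand, $\|\eta_1\phi_\la\|_{L^2}^2\to\int\eta_1^2d\mu\simeq\nn E_n^3$. By the Cauchy--Schwarz inequality,
\[
K\geq\liminf_{\la\to\infty}\NN_k[g_\la](t_n)\geq c_k\,\nn^{1/2}E_n^{k+3/2}.
\]
Since $\nn^{1/2}=\epsilon/(4C_k)$, we conclude that
\[
E_n\leq B:=\Big(\frac{4C_kK}{c_k\,\epsilon}\Big)^{\frac2{2k+3}} .
\]
This bound is independent of $n$, $z_0$ and $\ga$. Proposition \ref{prop:blue} is proved, and with it Theorem \ref{thm:main}. \qed

\end{document}
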